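\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bF}{\mathbb F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Alg}{\mathscr A_H}
\newcommand{\con}{\boldsymbol\nabla}
\newcommand{\curv}{\boldsymbol\theta}
\newcommand{\Trh}{\overline{\mathrm{Tr}}}
\DeclareMathOperator{\ind}{Index}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
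\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Local index formulas on filtered manifolds]{Local Index Formulas for Hypoelliptic Operators on Filtered Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A Heisenberg elliptic operator on a closed filtered manifold has a finite index. We compute it as the integral of a finite expression in the principal symbol, its inverse, a connection and its curvature. No condition is imposed on the depth of the filtration or on the osculating groups, and the formula has an equivariant version. Gorokhovsky and van Erp had obtained such formulas for contact manifolds. We also prove an index formula for maximally hypoelliptic differential operators built from arbitrary H\"ormander vector fields. For real analytic vector fields it is an integral over a cycle of tangent cones.
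\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Gorokhovsky and van Erp \cite{GvE20} expressed the index of a Heisenberg elliptic operator on a contact manifold as the integral of a differential form made from the principal symbol and a connection. In this paper we prove a formula of this kind on every closed filtered manifold. We then go on to filtrations whose rank is not constant.

\subsection{Heisenberg elliptic operators}\label{sec:filtered}
A \emph{filtered manifold} is a manifold $M$, of dimension $n$, with subbundles
\[ 0=H^0\subseteq H^1\subseteq\dots\subseteq H^r=TM,\qquad [\Gamma(H^i),\Gamma(H^j)]\subseteq\Gamma(H^{i+j}). \]
The bracket makes each fiber $V_m$ of $V=\bigoplus H^j/H^{j-1}$ a graded nilpotent Lie algebra. With the Campbell--Hausdorff product $xv$, it is the \emph{osculating group} at $m$. Its isomorphism type may vary with $m$. The dilation $\delta_t$ multiplies the $j$-th summand by $t^j$, and $d_H=\sum j\operatorname{rank}(H^j/H^{j-1})$ is the homogeneous dimension.

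In the Heisenberg calculus of $M$ \cite{Me,vEY19}, sections of $H^j$ have order $j$. The principal symbol $\sigma=\sigma_H(P)$ of an operator
\[ P\colon C^\infty(M,E)\to C^\infty(M,F) \]
is a family of homogeneous convolution operators on the groups $V_m$, taken modulo smoothing operators. $P$ is \emph{Heisenberg elliptic} if $\sigma$ is invertible.

\subsection{Index formulas on contact manifolds}
The first formulas are due to Boutet de Monvel \cite{Bo79} for Toeplitz operators, and to Epstein and Melrose (see \cite{Ep04}) for wider classes. For a manifold with a contact form and $E=F$ trivial, the theorem of \cite{GvE20} reads
\[ \ind P=\int_M\chi(\sigma_H(P))\wedge\hat A(M). \]
Here $\chi$ is the character of a curved differential graded algebra (dga) with a trace. Very recently the same authors proved a fixed point formula for compact groups that preserve the contact form \cite{GvE26}.

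Their construction uses two features of contact manifolds. There is a connection that preserves the group law of $V$, and the Heisenberg group provides a special trace. On a general filtered manifold no connection preserves the group law, so covariant differentiation is not a derivation of the symbol algebra.

\subsection{$K$-theoretic index theorems}
The $K$-theoretic results of van Erp and Baum--van Erp \cite{vE10,BvE14} were extended to all filtered manifolds by Mohsen \cite{Mo20} and Ewert \cite{Ew21}. The index is the Atiyah--Singer index of the preimage of the symbol class under a Connes--Thom isomorphism. Mohsen also describes this preimage by a family of operators on the spaces $L^2(V_m)$. Goffeng and Kuzmin \cite{GK22} obtain a characteristic class formula under hypotheses which include constant osculating groups and flat generic coadjoint orbits. It requires a noncanonical deformation of the symbol. For singular filtrations, Mohsen \cite{Mo22} expresses the index through the inverse of a localized Connes--Thom isomorphism.

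These theorems do not produce a differential form from the symbol. The McKean--Singer formula of Dave and Haller \cite{DH20} is local, but its integrand depends on the complete symbol. For the filtration given by a foliation the groups $V_m$ are abelian, and there is a formula of Perrot and Rodsphon \cite{PR14}.

\subsection{The index formula}\label{sec:formula}
Choose a Euclidean metric and a metric connection on each summand of $V$, and connections on $E$ and $F$. They induce a connection $\nabla$ on functions on the fibers $V_m$, and on the Clifford algebra $\Cl(V)$, in which $c(x)^2=|x|^2$. With $v=\sum v_j$ the graded decomposition, let
\[ \|v\|=\Big(\sum_j|v_j|^{2r!/j}\Big)^{1/(2r!)},\qquad \gamma=d_H\vol\{\|v\|\le1\}. \]
Let $L$ be convolution with the finite part of $-\gamma^{-1}\|v\|^{-d_H}$, cut off near $0$. Let $\epsilon$ be an odd variable with $\epsilon^2=0$. All commutators in this paper are graded. With $x$ the variable in $V_m$, put
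\[ \bA=\nabla+c(x)+\epsilon L,\qquad \con=[\bA,\,\cdot\,],\qquad \curv=\bA^2=|x|^2+\nabla^2-\epsilon[\nabla+c(x),L]. \]
For an invertible symbol $\sigma$, let
\[ \omega=\sigma^{-1}\con(\sigma),\qquad \curv_s=(1-s)\curv+s\,\sigma^{-1}\curv\sigma-s(1-s)\omega^2. \]
Let $\tau$ take the coefficient of $\epsilon$ and of the Clifford volume element, followed by the noncommutative residue on $V_m$. Define
\begin{equation}\label{eq:chi}
\chi(\sigma)=-\kappa_n\int_0^1\tau\big(\omega\,e^{-\curv_s}\big)\,ds,
\end{equation}
where $\kappa_n$ multiplies forms of degree $n-2j$ by $(-1)^{n(n-1)/2}\pi^{-n/2}(2\pi i)^j$. This is a closed form on $M$ with values in the orientation line.

\begin{theorem}\label{thm:main}
Let $M$ be a closed filtered manifold. If $P\colon C^\infty(M,E)\to C^\infty(M,F)$ is a Heisenberg elliptic operator of any order, then
\[ \ind P=\int_M\chi(\sigma_H(P))\wedge\hat A(M). \]
\end{theorem}

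Formula \eqref{eq:chi} is a finite sum, written out in \eqref{eq:finite}. Each term is a Gaussian moment times the residue of a homogeneous convolution kernel. Its value at $m$ depends only on the values at $m$ of the metric, the curvatures, the symbol and the bracket of $V$, and on the first covariant derivatives of the last two. No representation theory is involved. On a contact manifold our trace is not that of \cite{GvE20}, and we do not claim that the two integrands agree pointwise.

If $g$ is a symmetry, the same construction with an equivariant residue gives a closed form $\chi_g(\sigma)$ on the fixed point set $M^g$ (Definition \ref{def:chig}).

\begin{theorem}\label{thm:equiv}
Suppose in addition that a compact Lie group acts on $M$, $E$ and $F$, preserving the filtration and $P$. For every element $g$ of the group,
\[ \Tr(g|\ker P)-\Tr(g|\operatorname{coker}P)=\int_{M^g}\chi_g(\sigma_H(P))\wedge\hat A(M^g). \]
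\end{theorem}

\subsection{Singular filtrations}
Let $X_1,\dots,X_l$ be vector fields on a closed manifold whose iterated brackets span $TM$. We make no assumption of constant rank. The local models are now homogeneous spaces of a nilpotent group, the \emph{tangent cones}. In section \ref{sec:singular} we attach cycles $Z_t$, $0<t\le1$, to the vector fields. To the top order part $\sigma$ of an operator we attach a form $\beta(\sigma)$, which involves the coefficients of $\sigma$ and their first derivatives at one point at a time.

\begin{theorem}\label{thm:singular}
Let $P$ be a differential operator of order $k\ge1$ in $X_1,\dots,X_l$ such that $P$ and $P^*$ are maximally hypoelliptic. Then
\[ \ind P=\lim_{t\to0}\int_{Z_t}\beta(\sigma). \]
If $M$ and the $X_i$ are real analytic, then there is a closed current $Z$ of locally finite mass, independent of $P$ and supported over the set of tangent cones, such that
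\[ \ind P=\int_Z\beta(\sigma). \]
\end{theorem}

This theorem is less explicit than Theorem \ref{thm:main}, since $\beta$ involves a Green operator of the model and an operator trace. We do not treat singular filtrations with generators of unequal weights, which \cite{Mo22} allows.

\subsection{Residues and superconnections}
The plan of enlarging the symbol algebra to a curved dga with a trace is that of \cite{GvE20}. Our enlargement adjoins the polynomials on $V_m$. Coupling the symbol to a potential on $V_m$ is an idea of Mohsen \cite{Mo20}, related to Kasparov's dual Dirac element. Formula \eqref{eq:chi} is a Chern--Simons form for superconnections, as in \cite{Qu85,Ge93}. The use of $[L,\,\cdot\,]$ goes back to the Radul cocycle (see \cite{MN96}), and superconnections containing a logarithm occur in \cite{PR14}.

Sections \ref{sec:families} and \ref{sec:residue} set up the calculus and the residue for families. Section \ref{sec:character} attaches a closed form to an elliptic family with a Clifford potential, and section \ref{sec:model} specializes it to principal symbols. In section \ref{sec:proof} we deform a constant family, for which the form integrates to the index, into the family of principal symbols. No earlier index theorem is used. Section \ref{sec:singular} treats singular filtrations.

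\section{Families of Heisenberg operators}\label{sec:families}

In this section we fix notation for the calculus and prove two lemmas about it.

\subsection{The calculus}
A \emph{filtered family} is a submersion $\cX\to B$ whose vertical tangent bundle is filtered as in section \ref{sec:filtered}. An \emph{adapted frame} is a local vertical frame $X_1,\dots,X_n$, with weights $w_i$, such that the $X_i$ with $w_i\le j$ span $H^j$. On $\RR^n$ we put $\delta_tv=(t^{w_i}v_i)$.

An element of $\Psi^k$, $k\in\CC$, is a properly supported operator along the fibers whose kernel is smooth off the diagonal, and which modulo smoothing operators has the local form
\begin{equation}\label{eq:op}
Au(x)=\int a(x,v)\,u(e^{v\cdot X}x)\,dv,\qquad \int a(x,v)e^{iv\cdot\eta}\,dv\sim\sum_{j\ge0}a_{k-j}(x,\eta).
\end{equation}
Here $a(x,\cdot)$ is a distribution supported near $0$ that depends smoothly on $x\in\cX$, and $a_{k-j}(x,\delta_t\eta)=t^{k-j}a_{k-j}(x,\eta)$. A \emph{holomorphic family} of order $k-z$ is defined in the same way, with all data holomorphic for $\operatorname{Re}z>-1$ and the expansion locally uniform in $z$. The class of $A$ modulo smoothing operators is its \emph{complete symbol}.

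We use the following standard facts. See \cite{Me,DH22}, \cite{vEY19} (which includes families), and \cite[Section 6]{DH20} for holomorphic dependence.
\begin{itemize}
\item These classes do not depend on the frame. Orders add under composition, and products of holomorphic families are holomorphic. Each homogeneous term of a product depends continuously, and locally in $x$, on finitely many terms of the factors.
\item The leading term is the principal symbol. It acts on the osculating group by $u\mapsto\int a(v)u(xv)\,dv$, and it is multiplicative. It is invertible if and only if the complete symbol is invertible.
\end{itemize}

\subsection{Connections}\label{sec:conn}
Let $E\to\cX$ be a vector bundle. By a \emph{connection} on the family we mean the covariant derivative along a horizontal distribution of $\cX\to B$. In local coordinates $b^i$ on $B$ it is $\nabla=\sum db^i(\xi_i+\alpha_i)$, where $\xi_i$ lifts $\partial/\partial b^i$ and $\alpha_i$ is a matrix function. Connections form an affine space. The curvature $\nabla^2$ is a $2$-form with values in vertical differential operators. We do not ask that $\nabla$ preserve the filtration.

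\begin{lemma}\label{lem:comm}
Let $A\in\Psi^k$ and $\varphi\in C^\infty(\cX)$. Then $[\varphi,A]\in\Psi^{k-1}$, and $[\nabla,A]$ is a $1$-form with values in $\Psi^{k+r}$. The same holds for holomorphic families.
\end{lemma}
\begin{proof}
By Taylor expansion in $v$, multiplying $a$ by a smooth function of $(x,v)$ preserves the class \eqref{eq:op}. The order drops by one if the function vanishes at $v=0$. This proves the first claim.

Let $\xi$ lift a vector field on $B$. The vector $(e^{v\cdot X})_*\xi(x)-\xi(e^{v\cdot X}x)$ is vertical, so it equals $\sum\Gamma_i(x,v)\,\partial_{v_i}(e^{v\cdot X}x)$ for smooth functions $\Gamma_i$. Integration by parts shows that $[\xi,A]$ has kernel
\begin{equation}\label{eq:deriv}
\xi a-\sum_i\partial_{v_i}(\Gamma_i\,a).
\end{equation}
The derivative $\partial_{v_i}$ raises the order by $w_i\le r$.
\end{proof}

\subsection{Rescaling}\label{sec:rescale}
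On a filtered manifold choose a splitting $V\cong TM$. A graded connection on $V$ then has an exponential map. Put $\Phi_{m,t}(x)=\exp_m(\delta_tx)$ for $x$ in a small disc bundle $U\subset V$. The basic property of the tangent groupoid \cite{vEY17} is the following. If $X\in\Gamma(H^j)$, then $t^j\Phi_{m,t}^*X$ extends smoothly in $(m,x,t)$ to $t=0$, where it is the left invariant vector field on $V_m$ defined by the class of $X(m)$ in $H^j/H^{j-1}$. These vector fields make $U\times[0,1]\to M\times[0,1]$ a filtered family. We pull back vector bundles to it by $\Phi$.

\begin{lemma}\label{lem:rescale}
Let $P$ be Heisenberg elliptic of order $k$. Then $t^k\Phi_{m,t}^*P$ extends to an invertible complete symbol on $U\times[0,1]$, equal to $\sigma_H(P)$ at $t=0$.
\end{lemma}
\begin{proof}
If $P$ has symbol $\sum a_{k-j}$ in the frame $X_i$, then $t^k\Phi_{m,t}^*P$ has symbol $\sum t^ja_{k-j}(\Phi_{m,t}(x),\eta)$ in the frame $t^{w_i}\Phi_{m,t}^*X_i$. This is smooth up to $t=0$. The same construction applied to a parametrix gives the inverse.
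\end{proof}

\section{The residue}\label{sec:residue}

In this section we construct the traces that enter the formula. Until the end of section \ref{sec:proof}, $g$ generates a dense subgroup of a compact group that acts on $\cX$ and on the vector bundles, preserving each fiber and its filtration. All auxiliary choices are made invariant by averaging. For Theorem \ref{thm:main} the reader may take $g=1$.

\subsection{Meromorphic continuation}
For $g=1$ the next result is in \cite{DH20}, and for the classical calculus it is in \cite{Da06}. We use the integral representation of kernels from \cite{DS14}.

\begin{proposition}\label{prop:mero}
Let $A(z)$ be a holomorphic family of order $k-z$ whose kernel has support proper over $B$. The fiberwise trace $\Tr(gA(z))\in C^\infty(B)$, defined for large $\operatorname{Re}z$, extends meromorphically to $\operatorname{Re}z>-1$ with simple poles. Its residue at $0$ is a continuous function of finitely many homogeneous terms of $A(0)$, and depends only on their germs along $\cX^g$.
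\end{proposition}
\begin{proof}
The trace is an integral of the kernel over the points $(x,gx)$. The part away from $\cX^g$ is holomorphic, so we work near a fixed point. Choose an adapted frame $(X',X'')$ such that along $\cX^g$ the $X'$ span the fixed vectors and the $X''$ span their invariant complement. Write $x=e^{u\cdot X''}y$ with $y\in\cX^g$. Define $v=(v',v'')$, as a function of $(y,u)$, by $gx=e^{v\cdot X}x$.

We have $gx=e^{u\cdot g_*X''}y$, and $g_*$ preserves weights. By section \ref{sec:rescale}, $\delta_t^{-1}v(y,\delta_tu)$ is smooth up to $t=0$. At $t=0$, $u=0$, the $u$-derivative of its second component is the graded part of $g-1$ on the normal space, which is invertible. We may therefore use $(y,v'')$ as coordinates. Then $v'=\Upsilon(y,v'')$, and $\Upsilon_t=\delta_t^{-1}\Upsilon(y,\delta_tv'')$ is smooth at $t=0$ for small $v''$. Thus the Taylor series in $v''$ of the $i$-th component of $\Upsilon$ has no term of weight less than $w_i$. After cutting off $\Upsilon$, it follows that $\Upsilon_t$ is smooth for $0\le t\le1$ and all $v''$, with derivatives of polynomial growth in $v''$.

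Choose $\varphi\in C_c^\infty(\RR^n\setminus0)$ with $\int_0^\infty\varphi(\delta_t\eta)\,dt/t=1$. Let $b_j(z,x,v)$ be the Schwartz function of $v$ with Fourier transform $\varphi\,a_{k-z-j}$. Up to a holomorphic remainder with as many continuous derivatives as we wish, the kernel $a$ is a finite sum of terms
\[ \int_0^1t^{z-k+j-d_H}\,b_j(z,x,\delta_t^{-1}v)\,\frac{dt}t. \]
Insert such a term in the trace and replace $v''$ by $\delta_tv''$. We obtain $\int_0^1t^{z-k+j-d'}I_j(z,t)\,dt/t$, where $d'$ is the sum of the weights of $X'$ and
\[ I_j(z,t)=\int\tr\,(\rho\,b_j)\big(z,(y,\delta_tv''),(\Upsilon_t,v'')\big)\,dy\,dv''. \]
The smooth, compactly supported matrix $\rho(x)$ collects $g$, the cutoff and the Jacobians. The function $I_j$ is holomorphic in $z$, and smooth in $t\in[0,1]$ and on $B$. Its Taylor expansion at $t=0$ gives the continuation. The residue at $0$ is a finite sum of Taylor coefficients of the $I_j(0,t)$.
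\end{proof}

We denote this residue by $\Res_gA(0)$. For $g=1$ the proof gives $\Res A=\int\res(A)$, where
\[ \res(A)=(2\pi)^{-n}\int\varphi(\eta)\tr a_{-d_H}(x,\eta)\,d\eta \]
is integrated against the density dual to the frame. It is the coefficient of $-\log\|v\|$ in $\tr a(x,v)$.

\subsection{The logarithm}
A \emph{regularizer} is an invariant holomorphic family $\Lambda(z)$ of order $-z$ with $\Lambda(0)=1$. A local example has kernel
\begin{equation}\label{eq:reg}
\gamma^{-1}z\,\|v\|^{z-d_H}\psi(\|v\|),
\end{equation}
with $\psi$ a cutoff equal to $1$ near $0$. Regularizers form a convex set, and exist by partition of unity. Put $L=-\Lambda'(0)$, and let $\Trh_gA$ be the constant term of $\Tr(gA\Lambda(z))$ at $z=0$.

\begin{lemma}\label{lem:res}
Let $A,A'$ be invariant operators in the calculus, with the support of $A$ proper over $B$. Then $[A',L]$ is in the calculus, with the order of $A'$, and $[\nabla,L]$ has values in $\Psi^r$. Moreover
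\begin{gather*}
\Res_g[A',A]=0,\qquad \Res_g[A,L]=0,\qquad d\Res_gA=\Res_g[\nabla,A],\\
\Trh_g[A',A]=\Res_g(A[A',L]),\qquad d\,\Trh_gA=\Trh_g[\nabla,A]-\Res_g(A[\nabla,L]).
\end{gather*}
\end{lemma}
\begin{proof}
The holomorphic families $[A',\Lambda(z)]$ and $[\nabla,\Lambda(z)]$ vanish at $z=0$. Divided by $z$ they are again holomorphic families, with values $-[A',L]$ and $-[\nabla,L]$ at $0$. For large $\operatorname{Re}z$ we have
\[ \Tr\big(g[A',A\Lambda]\big)=0,\qquad \Tr\big(g[A,\Lambda]\big)=0,\qquad d\Tr(gA\Lambda)=\Tr\big(g[\nabla,A\Lambda]\big). \]
Expand by the Leibniz rule, and compare residues and constant terms at $z=0$.
\end{proof}

Off the diagonal, the kernel of $\Lambda(z)$ is holomorphic and vanishes at $z=0$. So for a \emph{differential} operator $A$, the value $\Trh_gA$ depends only on the germs of $A$ and $\Lambda$ along $\cX^g$. By inserting an invariant cutoff, we extend $\Res_g$ to complete symbols, and $\Trh_g$ to differential operators, whose support meets $\cX^g$ in a set that is proper over $B$.

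\begin{corollary}\label{cor:radul}
The left hand side in Theorem \ref{thm:equiv} equals
\[ \Trh_g(1_E)-\Trh_g(1_F)-\Res_g(P^{-1}[L,P]), \]
where $P^{-1}$ is the inverse complete symbol.
\end{corollary}
\begin{proof}
With $Q$ an invariant parametrix, it equals $\Tr g(1-QP)-\Tr g(1-PQ)$. This is $\Trh_g(1_E)-\Trh_g(1_F)+\Trh_g[P,Q]$. Now apply Lemma \ref{lem:res}.
\end{proof}

\section{A curved dga and its character}\label{sec:character}

In this section we attach a closed form on $B$ to the following data.
\begin{itemize}
\item A filtered family $\cX\to B$, with bundles $E,F$ that carry connections and regularizers.
\item An invariant invertible complete symbol $P$ from $E$ to $F$.
\item A Euclidean bundle $W\to B$ of rank $N$ with a metric connection, on which $g$ acts trivially.
\item An invariant smooth map $\phi\colon\cX\to W$ over $B$. We put $h=|\phi|^2$.
\end{itemize}

\subsection{The curved dga}
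Let $\Omega$ be the graded tensor product of $\CC[\epsilon]/(\epsilon^2)$, the forms on $B$, the sections of $\Cl(W)$, and the invariant complete symbols of integer order. The symbols are even. Let $c_1,\dots,c_N$ be the Clifford generators of a local orthonormal frame of $W$. If $\alpha_{ij}$ is the connection matrix, we include $\frac14\sum\alpha_{ij}c_ic_j$ in $\nabla$. Put
\[ \bA^0=\nabla+c(\phi),\qquad\bA=\bA^0+\epsilon L,\qquad\curv^0=(\bA^0)^2,\qquad\curv=\bA^2=\curv^0-\epsilon[\bA^0,L]. \]
By Lemmas \ref{lem:comm} and \ref{lem:res}, $\curv\in\Omega$ and $\con=[\bA,\,\cdot\,]$ is a derivation of $\Omega$. Both are independent of the frame. We have $\con^2=[\curv,\,\cdot\,]$ and $\con(\curv)=0$.

For a form $\alpha$ define
\[ \tau(\epsilon\,\alpha\,c_1\cdots c_N\,A)=\alpha\Res_gA,\qquad\zeta(\alpha\,c_1\cdots c_N\,A)=\alpha\,\Trh_gA, \]
and let $\tau$ and $\zeta$ vanish on the other monomials in $\epsilon,c_1,\dots,c_N$. The values are forms twisted by the orientation line of $W$. We use $\tau$ and $\zeta$ under the support condition of section \ref{sec:residue}, and $\zeta$ only for differential operators $A$. The coefficient of $c_1\cdots c_N$ vanishes on graded commutators in the Clifford algebra. So by Lemma \ref{lem:res}, $\tau$ is a graded trace and
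\begin{equation}\label{eq:closed}
\tau(\con a)=-d\tau(a).
\end{equation}

\subsection{Functions of the curvature}
Call an even element $\Theta\in\Omega$ \emph{admissible} if its component of degree zero in $\epsilon$ and in forms equals $h$ modulo order $-1$. For $f\in C^\infty[0,\infty)$ define
\begin{equation}\label{eq:calc}
f(\Theta)=\sum_{j\ge0}\frac{f^{(j)}(h)}{j!}K_j,\qquad K_0=1,\quad K_{j+1}=K_j\Theta-hK_j.
\end{equation}
We have $K_{j+1}=K_j(\Theta-h)+[K_j,h]$. So each step either lowers the order, or raises the degree in $\epsilon$ and forms at a bounded cost in order. Hence $K_j$ has order at most $C-j$, and the series defines an element of $\Omega$.

Fix $h_0>0$ such that $\cX^g\cap\{h\le h_0\}$ is proper over $B$.

\begin{lemma}\label{lem:calc}
The map $f\mapsto f(\Theta)$ is multiplicative and commutes with conjugation by $P$. A continuous derivation that kills $\Theta$ kills $f(\Theta)$. If $f\in C_c^\infty[0,h_0)$, $a$ is odd, and $\alpha$ is $\epsilon$ or a $1$-form, then
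\[ \tau f(\Theta+\alpha a)=\tau f(\Theta)+\tau(\alpha a\,f'(\Theta)). \]
\end{lemma}
\begin{proof}
Left multiplication by $h$ commutes with right multiplication by $\Theta$. The binomial theorem then shows that \eqref{eq:calc} has its usual meaning for polynomials. Each homogeneous term of $f(\Theta)$ is continuous in $f$, and polynomials are dense in $C^\infty[0,\infty)$. This proves the first assertions.

Choose $f_0\in C_c^\infty[0,h_0)$ equal to $1$ near $\supp f$. For a polynomial $p$, the trace property gives
\[ \tau\big(f_0(\Theta)(p(\Theta+\alpha a)-p(\Theta))\big)=\tau\big(\alpha a\,(f_0p')(\Theta)\big). \]
Let $p\to f$. The factor $f_0(\Theta)$ can then be dropped, because it equals $1$ near the support of the other factor.
\end{proof}

\subsection{The character}
Write $\curv_E,\curv_F$ for the curvatures on the two bundles. Let $\omega=P^{-1}\con(P)$, so that $\bA+\omega=P^{-1}\bA P$, and put
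\[ \curv_s=(\bA+s\omega)^2=(1-s)\curv_E+sP^{-1}\curv_FP-s(1-s)\omega^2. \]
By Lemma \ref{lem:comm}, $\curv_s$ is admissible. The $\epsilon$-free part $f(\curv^0)$ of $f(\curv)$ is a differential operator. For $f\in C_c^\infty[0,h_0)$ define
\begin{equation}\label{eq:Chf}
\Ch_f=\zeta f(\curv_E)-\zeta f(\curv_F)-\int_0^1\tau(\omega f(\curv_s))\,ds.
\end{equation}
This form is compatible with pullback in $B$, and depends only on the data near $\cX^g\cap\{h\le h_0\}$.

\begin{proposition}\label{prop:closed}
$\Ch_f$ is closed.
\end{proposition}
\begin{proof}
Let $f_1\in C_c^\infty[0,h_0)$ satisfy $f_1'=f$. On $B\times[0,1]$ the superconnection $ds\,\partial_s+\bA+s\omega$ has curvature $\curv_s+ds\,\omega$. By \eqref{eq:closed} and Lemma \ref{lem:calc}, the form
\[ \tau f_1(\curv_s+ds\,\omega)=\tau f_1(\curv_s)-ds\wedge\tau(\omega f(\curv_s)) \]
is closed. Since $f_1(\curv_1)=P^{-1}f_1(\curv_F)P$, it follows that
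\[ d\int_0^1\tau(\omega f(\curv_s))\,ds=\tau f_1(\curv_E)-\tau f_1(\curv_F). \]
On either bundle $[\bA^0,f(\curv^0)]=0$. The last two identities of Lemma \ref{lem:res}, followed by Lemma \ref{lem:calc} with $\alpha=\epsilon$, give
\[ d\,\zeta f(\curv)=-\tau\big(\epsilon f(\curv^0)[\bA^0,L]\big)=\tau f_1(\curv). \]
The terms of $d\Ch_f$ therefore cancel.
\end{proof}

\subsection{A deformation invariant}
Now drop the properness assumption. Assume instead that $\dim B=N$, that the orientation lines of $B$ and $W$ are identified, and that the \emph{zero set} $\cX^g\cap\{\phi=0\}$ is compact. Let $f\in C_c^\infty[0,h_0)$, with $h_0$ arbitrary.

Choose an invariant, relatively compact, open neighborhood $\cX'$ of the zero set. For large $C$ we have $C^2h>h_0$ on $\cX^g\cap\partial\cX'$. Then the data $(\cX',C\phi)$ define a compactly supported form $\Ch_f$, and we put $I_f=\int_B\Ch_f$.

\begin{corollary}\label{cor:inv}
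$I_f$ depends only on the germ of the data along the zero set. It is independent of the metric, the connections and the regularizers. It is constant in every smooth deformation whose total zero set is compact. If $h$ is proper on $\cX^g$, it can be computed with $\cX'=\cX$ and $C=1$.
\end{corollary}
\begin{proof}
A deformation is a set of data over $B\times[0,1]$, so Stokes' theorem and Proposition \ref{prop:closed} apply. This covers a change of $C$, and linear interpolation of the auxiliary choices. Two choices of $\cX'$ give the same form once $C$ is large. If $h$ is proper, the support stays compact as $C$ decreases to $1$.
\end{proof}

\section{An enlarged symbol algebra}\label{sec:model}

In this section we apply the construction to principal symbols, and pass to $f(\lambda)=e^{-\lambda}$.

Let $M_0$ be a component of $M^g$, of dimension $n_0$. The \emph{model data} are
\[ \cX=V|_{M_0}\to M_0,\qquad P=\sigma,\qquad W=V^g\cong TM_0,\qquad\phi(x)=x^g, \]
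where $x^g$ is the orthogonal projection of $x$ to $V^g$. We use the connection of section \ref{sec:formula} and the regularizer \eqref{eq:reg}. Note that $[\nabla,c(x^g)]=0$.

\subsection{Polynomial coefficients}
Let $\Alg$ consist of the finite sums $\sum p_ia_i$, where $p_i$ is a polynomial on the fibers of $V$ and $a_i$ is a principal symbol of integer order, acting by convolution.

\begin{lemma}\label{lem:poly}
$\Alg$ is an algebra, stable under conjugation by $\sigma$. The elements $\curv$, $\omega$ and $\curv_s$ of the model data have coefficients in $\Alg$.
\end{lemma}
\begin{proof}
The group law is polynomial. If $p(xv)=\sum p_j'(x)p_j''(v)$, then $a\circ p=\sum p_j'\circ(p_j''a)$, where $p_j''a$ is the pointwise product with the kernel. This proves the first claim. In particular $\Alg$ contains the differential operators with polynomial coefficients, such as the coefficients of $\nabla^2$.

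In a frame of $V$ that is parallel at $m$, the function in \eqref{eq:deriv} is
\[ \Gamma(x,v)=\big(\partial_v(xv)\big)^{-1}\,\nabla(xv), \]
where $\nabla(xv)$ is the covariant derivative of the Campbell--Hausdorff polynomial. The matrix $\partial_v(xv)$ is unipotent, so $\Gamma$ is a polynomial. This takes care of $[\nabla,\sigma]$.

Let $\ell$ be the kernel of $L$. The kernels of $[L,p]$ and $[\nabla,L]$ are $(p(xv)-p(x))\ell$ and $-\sum\partial_{v_i}(\Gamma_i\ell)$. The polynomial factors vanish at $v=0$, so no finite part is needed, and both operators have coefficients in $\Alg$. Finally, dilation changes $L$ by a constant modulo smoothing operators. So $[L,\sigma]$ is a homogeneous convolution operator.
\end{proof}

\subsection{The character of a symbol}
For a convolution operator $a$, the distribution $\varphi\mapsto\Res_g(\varphi a)$ on $V_m$ is supported on the subgroup $V_m^g$. It is invariant under left translation by this subgroup. It therefore has the form $\int_{V_m^g}\mathsf D\varphi$, with $\mathsf D$ a left invariant differential operator depending smoothly on $m$. The same holds for $\Trh_g(\varphi a)$ when $a$ is a left invariant differential operator.

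By \eqref{eq:calc} and Lemma \ref{lem:poly}, $\Ch_f$ is thus a finite sum of integrals $\int_{V^g_m}f^{(j)}(|x|^2)p(x)\,dx$, with $p$ a form-valued polynomial. We write $f\to e^{-\lambda}$ for the limit along $f(\lambda)=e^{-\lambda}\psi(\lambda/C)$ as $C\to\infty$. In this limit $\Ch_f$ converges with all its derivatives.

\begin{definition}\label{def:chig}
On $M_0$ we put
\[ \chi_g(\sigma)=\kappa_{n_0}\lim_{f\to e^{-\lambda}}\Ch_f=\kappa_{n_0}\Big(\zeta e^{-\curv_E}-\zeta e^{-\curv_F}-\int_0^1\tau(\omega e^{-\curv_s})\,ds\Big). \]
\end{definition}

By Proposition \ref{prop:closed}, $\chi_g(\sigma)$ is closed. The same proposition over $M_0\times[0,1]$ shows that its class is independent of the choices and invariant under homotopies of $\sigma$.

Let $g=1$. The kernel \eqref{eq:reg} vanishes to high order on the diagonal when $\operatorname{Re}z$ is large. So $\Trh$ vanishes on differential operators, and Definition \ref{def:chig} reduces to \eqref{eq:chi}. Explicitly, with $K_0=1$ and $K_{j+1}=K_j\curv_s-|x|^2K_j$,
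\begin{equation}\label{eq:finite}
\chi(\sigma)=-\kappa_n\sum_{j=0}^{d_H+(r+1)n}\frac{(-1)^j}{j!}\int_0^1\tau\big(e^{-|x|^2}K_j\,\omega\big)\,ds.
\end{equation}
The sum stops because the part of $K_j\omega$ of form degree $q$ has order at most $(r+1)q-j$. Its terms are evaluated by
\[ \Res\big(e^{-|x|^2}p\,a\big)=\res(a)\int_{V_m}e^{-|x|^2}p(x)\,dx. \]

If $E'$ is a bundle with curvature $R'$, replacing $\sigma$ by $\sigma\otimes1_{E'}$ adds the commuting term $R'$ to $\curv_s$. Hence
\begin{equation}\label{eq:twist}
\chi(\sigma\otimes1_{E'})=\chi(\sigma)\wedge\Ch(E').
\end{equation}
So Theorem \ref{thm:main} computes all twisted indices of $P$ from the single form $\chi(\sigma)$.

\begin{example}
We check the constants on $\partial_1+i\partial_2$ on a flat torus, with the trivial filtration. The symbol of $L$ is $\log|\eta|$ plus a constant, and
\[ \omega=\frac{i(c_1+ic_2)}{\eta_1+i\eta_2},\qquad\curv=|x|^2-i\epsilon\,\frac{c(\eta)}{|\eta|^2}. \]
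The coefficient of $\epsilon c_1c_2$ in $\omega e^{-\curv_s}$ has leading term $-ie^{-|x|^2}|\eta|^{-2}$, with residue $-i/2$. So $\chi(\sigma)=1$. With \eqref{eq:twist} we recover the Riemann--Roch number $\int c_1(E')$.
\end{example}

\section{Proof of the index formula}\label{sec:proof}

We now prove Theorem \ref{thm:equiv}. Theorem \ref{thm:main} is the case $g=1$.

Put $k_q=(-1)^{q(q-1)/2}\pi^{q/2}$ and $\hat A(R)=\det^{1/2}\big(\frac{R/2}{\sinh(R/2)}\big)$. The $\hat A$-class of a bundle with curvature $R$ is represented by $\hat A(R/2\pi i)$. We need the following formula of Mathai and Quillen \cite{MQ86}. Let $\cN$ be a Euclidean bundle of even rank $q$, with a metric connection of curvature $R$ and fiber variable $\nu$. With $\curv_\cN=(\nabla-c(\nu))^2$,
\begin{equation}\label{eq:MQ}
\int_{\text{fiber}}\big(\text{coefficient of $c_1\cdots c_q$ in }e^{-\curv_\cN}\big)=k_q\,\hat A(R)^{-1}.
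\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
The three terms in Corollary \ref{cor:radul} are local along $M^g$. Let $i_0$ be the contribution of a component $M_0$. We must show that $i_0=\int_{M_0}\chi_g(\sigma)\wedge\hat A(M_0)$.

Embed $M_0$ in $\RR^N$ with normal bundle $\cN$ of even rank $q=N-n_0$. Let $U$ be an invariant tubular neighborhood of $M_0$ in $M$. Let $\iota\colon U\to M_0\subset\RR^N$ be its projection.

\smallskip\noindent\emph{Step 1: the constant family.}
Take $B=\RR^N$, $\cX=B\times U$ and $W=B\times\RR^N$, with $P$ and $\Lambda$ constant and $\nabla=d$. Put
\[ \phi_u(b,y)=u\,\iota(y)-b,\qquad0\le u\le1. \]
The total zero set is compact, so $I_f$ is independent of $u$. At $u=0$ the potential commutes with all symbols, and
\[ \omega=\epsilon P^{-1}[L,P],\qquad\curv_s=|b|^2-\sum db^i\,c_i. \]
So $\Ch_f$ is $i_0$ times the coefficient of $c_1\cdots c_N$ in $f(|b|^2-\sum db^ic_i)$. For the exponential, this coefficient is $(-1)^{N(N-1)/2}e^{-|b|^2}db^1\cdots db^N$. Therefore
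\begin{equation}\label{eq:end1}
\lim_{f\to e^{-\lambda}}I_f=k_N\,i_0.
\end{equation}

\smallskip\noindent\emph{Step 2: linearization.}
At $u=1$ the zero set is $\{(m,m):m\in M_0\}$. Near it write $b=m+\nu$ and $y=\exp_m x$, with $\nu\in\cN_m$ and $x\in V_m$. This identifies the base with an open subset of $\cN$, and $W$ with $V^g\oplus\cN$. We have
\[ \phi_1=x^g-\nu+O(|x|^2). \]
On the fixed set $x=x^g$. So the linear homotopy to $\phi=x^g-\nu$ creates no zeros on the fixed set near the old ones, and it does not change $I_f$.

\smallskip\noindent\emph{Step 3: rescaling.}
Keep $\phi=x^g-\nu$ fixed. Deform the filtration and the operator from $t=1$ to $t=0$ by Lemma \ref{lem:rescale}. Again $I_f$ is unchanged. At $t=0$ the operator is $\sigma$, and the data extend to the whole pullback of $V$ to $\cN$. There $h=|x^g|^2+|\nu|^2$ is proper on the fixed set. By Corollary \ref{cor:inv} we may take $C=1$. We may also use the metric, connections and regularizers of the model data, together with a metric connection on $\cN$.

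\smallskip\noindent\emph{Step 4: integration over the normal bundle.}
Now $\omega$ is that of the model data, and each curvature is the sum of the model curvature and the commuting element $\curv_\cN$. As in section \ref{sec:model}, all integrands are polynomials times derivatives of $f$, so we may let $f\to e^{-\lambda}$ under the integral sign. The exponentials factor, and \eqref{eq:MQ} gives
\[ \lim_{f\to e^{-\lambda}}I_f=k_q\int_{M_0}\big(\kappa_{n_0}^{-1}\chi_g(\sigma)\big)\wedge\hat A(R)^{-1}=k_qk_{n_0}\int_{M_0}\chi_g(\sigma)\wedge\hat A(\cN)^{-1}. \]
Since $q$ is even, $k_qk_{n_0}=k_N$. Since $TM_0\oplus\cN$ is trivial, $\hat A(\cN)^{-1}=\hat A(M_0)$ in cohomology. Comparison with \eqref{eq:end1} completes the proof.
\end{proof}

\section{Maximally hypoelliptic operators}\label{sec:singular}

In this section we prove Theorem \ref{thm:singular}. The deformation is that of section \ref{sec:proof}, but an operator trace takes the place of the residue.

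Assume that the brackets of length at most $r$ of $X_1,\dots,X_l$ span $TM$. We use unitary connections on $E,F$ and let operators act on half-densities, so that each $X_i$ is skew-adjoint. Write
\[ P=\sum_{|I|\le k}A_IX_I,\qquad D=\begin{pmatrix}0&P^*\\P&0\end{pmatrix}, \]
where $X_I$ is a word of length $|I|$ in the $X_i$. Let $\cH^s$ be the completion of the smooth sections in the norm $\|u\|_s=\sum_{|I|\le s}\|X_Iu\|_{L^2}$. We use maximal hypoellipticity in the following form \cite{AMY22,Mo22}: if $u\in L^2$ and $Du\in\cH^s$ for an integer $s\ge0$, then $u\in\cH^{s+k}$ and $\|u\|_{s+k}\le C_s(\|Du\|_s+\|u\|)$. In particular $D$ is self-adjoint on $\cH^k$, with compact resolvent.

Integration by parts gives $\|u\|_j^2\le C\|u\|_{j+1}\|u\|_{j-1}$. It follows that, uniformly for $0<\hbar\le1$,
\begin{equation}\label{eq:max}
\sum_{|I|\le s+k}\hbar^{|I|}\|X_Iu\|\le C_s\Big(\sum_{|I|\le s}\hbar^{|I|+k}\|X_IDu\|+\|u\|\Big).
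\end{equation}

\subsection{Tangent cones}
Let $\fg$ be the free nilpotent Lie algebra of step $r$ on $l$ generators, with a graded Euclidean metric and an orientation. Let $G$ be its group. By adding zero vector fields to the list, we arrange that $N=\dim\fg>2n$. Substituting $tX_i$ for the generators in brackets of length at most $r$ defines a linear map $\natural_t$ from $\fg$ to vector fields on $M$. For $0<t\le1$ put
\[ \fh_{m,t}=\{a\in\fg:\natural_t(a)(m)=0\}. \]
This is a point in the Grassmannian $\Gr$ of subspaces of codimension $n$. Let $M_t\subset M\times\Gr$ be the graph of $m\mapsto\fh_{m,t}$. Let $\bB$ be the closure of $\bigcup M_t\times\{t\}$ in $M\times\Gr\times[0,1]$. This blow-up comes from \cite{AMY22,Mo24}.

For $b=(m,\fh,t)$ let $\Omega_b$ be the ball of radius $\varepsilon$ in $\fh^\perp$, and put $\Phi_b(x)=e^{\natural_t(x)}m$. The next lemma is a form of the scaling theorem of \cite{NSW85}.

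\begin{lemma}\label{lem:chart}
For small $\varepsilon\le1$ there are vector fields $Y_b(a)$ on $\overline\Omega_b$, linear in $a\in\fg$ and smooth in $b\in M\times\Gr\times[0,1]$, which span the tangent spaces and have the following properties for $b\in\bB$. If $t>0$, then $\Phi_b$ embeds $\overline\Omega_b$ in $M$ and $Y_b(a)=\Phi_b^*\natural_t(a)$. If $t=0$, then $\fh$ is a subalgebra and $Y_b$ is the action of $\fg$ on the tangent cone $\exp(\fh)\backslash G$.
\end{lemma}
\begin{proof}
There are bilinear maps $\mu_{y,t}$ on $\fg$, smooth in $(y,t)\in M\times[0,1]$, with $\mu_{y,0}$ the bracket of $\fg$, such that $[\natural_ta,\natural_ta']=\natural_t(\mu_{y,t}(a,a'))$ at $y$. Indeed, let $a,a'$ have degrees $i,j$. If $i+j\le r$, take their bracket. Otherwise choose $\mu_{y,1}(a,a')$ and apply $t^{i+j}\delta_t^{-1}$. The space $\fh_{m,t}$ is closed under $\mu_{m,t}$, so its limits are subalgebras.

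Let $y(s)=e^{s\natural_t(x)}m$, and solve $U'=-\mu_{y(s),t}(x,U\,\cdot\,)$ in $\operatorname{End}\fg$ with $U(0)=1$. The flow carries $\natural_t(a)(m)$ to $\natural_t(U(s)a)(y(s))$. Put $S=\int_0^1U(s)^{-1}ds$. The inverse of the time one flow then carries $\natural_t(a)(\Phi_b(x))$ to $\natural_t(U(1)^{-1}a)(m)$, and $d\Phi_b(x)a$ to $\natural_t(Sa)(m)$. With $\Pi$ the orthogonal projection to $\fh^\perp$, define
\[ Y_b(a)(x)=(\Pi S|_{\fh^\perp})^{-1}\,\Pi\,U(1)^{-1}a. \]
This makes sense for small $x$, because $S=1+O(|x|)$. The same calculation on $\exp(\fh)\backslash G$ identifies $Y_b$ at $t=0$.

It remains to prove injectivity. For $a\in\fh^\perp$ we have $Y_b(a)(0)=a$. So any two points of $\overline\Omega_b$ are joined, within a slightly larger ball, by the time one flow of some $Y_b(a)$ with $a\in\fh^\perp$ and $|a|\le C\varepsilon$. If they have the same image, then $\natural_t(a)$ has a corresponding orbit $y$ of period one. Embed $M$ in Euclidean space. Since $\int_0^1y'=0$,
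\[ \sup|y'|\le\sup|y''|\le C'|a|\sup|y'|. \]
For small $\varepsilon$ the orbit is constant. As $\Phi_b$ is an immersion, the two points coincide.
\end{proof}

Trivialize $E,F$ by parallel transport along the curves $y(s)$. The $tX_i$ become skew-adjoint first order operators $Y_i$ on $C^\infty(\overline\Omega_b,E_m\oplus F_m)$, with coefficients smooth in $b\in M\times\Gr\times[0,1]$. The rescaled operator and its frozen principal part are
\[ P_b=\sum_{|I|\le k}t^{k-|I|}(\Phi_b^*A_I)\,Y_I,\qquad\sigma_b=\sum_{|I|=k}A_I(m)\,Y_I. \]
Their difference is $t\sum_{|I|\le k}A'_IY_I$ with smooth $A'_I$. On a tangent cone both are the action of the principal symbol.

\subsection{The Green operator}
Let $\cS$ be the space of smooth sections on $\overline\Omega_b$ that vanish to infinite order at the boundary. Put
\[ \varrho=(\varepsilon^2-|x|^2)^{-2},\qquad T_b=\begin{pmatrix}i\varrho^k&P_b^*\\P_b&i\varrho^k\end{pmatrix},\qquad\|u\|_{s,a}=\sum_{|I|\le s}\|\varrho^{a-|I|}Y_Iu\|. \]

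\begin{lemma}\label{lem:green}
For $b\in\bB$ the operator $T_b$ is bijective on $\cS$, and
\[ \|T_b^{-1}v\|_{s+k,s+k}\le C_s\|v\|_{s,s}, \]
with $C_s$ independent of $b$. In local orthogonal trivializations, $T_b^{-1}v\in\cS$ is continuous in $b$.
\end{lemma}
\begin{proof}
Let $t>0$ and work on $M$, with $Y_i=tX_i$. First let $\varrho\ge1$ be any smooth function on $M$ with
\begin{equation}\label{eq:weight}
|Y_I\varrho|\le C_I\varrho^{1+|I|/2},
\end{equation}
and put $T=t^kD+i\varrho^k$. The constants below depend on $t$ and $\varrho$ only through the $C_I$.

Choose $\psi\in C_c^\infty(-1,1)$ whose integer translates sum to $1$. Apply \eqref{eq:max} with $\hbar=2^{-j}t$ to $\psi(\log_2\varrho-j)u$, multiply by $2^{ja}$, and take the $\ell^2$ sum over $j\ge0$. Commutators with the cutoffs contain fewer derivatives of $u$, so
\[ \|u\|_{s+k,a}\le C\big(\|Tu\|_{s,a-k}+\|u\|_{s+k-1,a}\big). \]
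Integration by parts gives $\|u\|_{j,a}^2\le C\|u\|_{j+1,a}\|u\|_{j-1,a}$. So the last term can be replaced by $\|u\|_{0,a}$.

Next take the imaginary part of $\langle Tu,\varrho^{2a-k}u\rangle$. Since $D$ is symmetric, it contributes only through $[t^kD,\varrho^{2a-k}]$. By \eqref{eq:weight} we get
\[ \|u\|_{0,a}\le\|Tu\|_{0,a-k}+C\|u\|_{k,a-1/2}, \]
with $C=0$ when $a=k/2$. Induction on $a\ge k/2$ in steps of $1/2$ gives $\|u\|_{s+k,a}\le C\|Tu\|_{s,a-k}$. The operator $T\colon\cH^k\to L^2$ has index zero and is injective. By regularity it is bijective on smooth sections.

Return to the weight on the ball. Approximate it by $\varrho_j=j\lambda(\varrho/j)$, where $\lambda$ is smooth, concave and nondecreasing, equal to the identity on $[0,1]$ and to $2$ on $[3,\infty)$. Extended by the constant $2j$, the $\varrho_j$ satisfy \eqref{eq:weight} uniformly in $j$ and $b$. For $v\in\cS$, the corresponding solutions $u_j$ have a subsequence that converges in $C^\infty(M)$. The limit vanishes outside the ball, because $\varrho_j\to\infty$ there. So it lies in $\cS$, solves $T_bu=v$, and satisfies the stated estimate.

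For every $b$, injectivity follows from $\operatorname{Im}\langle T_bu,u\rangle=\|\varrho^{k/2}u\|^2$. By Lemma \ref{lem:chart}, each coordinate derivative is a combination of the $Y_I$ with $|I|\le r$, uniformly on $\bB$. So the $T_b^{-1}v$ with $t>0$ form a bounded, hence precompact, subset of $\cS$. As $b\to b_0$, every limit point solves $T_{b_0}u=v$. This gives surjectivity and the estimate at $t=0$, and uniqueness gives continuity.
\end{proof}

\subsection{The character}\label{sec:beta}
Let $\mathcal Z$ be the manifold of triples $(m,\fh,\nu)$ with $\nu\in\fh$, and let $Z_t$ be its part over $M_t$. The $N$-manifold $Z_t$ is oriented by $TM\oplus\fh\cong\fh^\perp\oplus\fh=\fg$. The canonical connection of $\fh^\perp$ and the connections of $E,F$ induce a connection $\nabla$ on the spaces $\cS$ over $\mathcal Z$.

Fix a smooth function $\psi_0$ on $\fg$, supported in $|w|\le\varepsilon/2$, with $\psi_0(0)>0$. With $w=x-\nu$ put
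\begin{equation}\label{eq:bott}
\phi=\frac{w}{(|w|^2+\psi_0(w)^4)^{1/2}},\qquad\psi=\frac{\psi_0(w)}{(|w|^2+\psi_0(w)^4)^{1/4}},
\end{equation}
so that $|\phi|^2+\psi^4=1$. Let $Q_b$ be the entry of $T_b^{-1}$ that maps $F$ to $E$. We now regard $E$ as even and $F$ as odd, and define
\[ \mathsf G=\begin{pmatrix}0&Q_b\\P_b&0\end{pmatrix},\qquad\bF=c(\phi)+\psi\,\mathsf G\,\psi. \]
Let $\Str$ be the operator supertrace of the coefficient of the volume element of $\Cl(\fg)$. Fix a large integer $J$. In the manner of the Calder\'on--Fedosov formula, let $\beta(P)$ be the component of degree $N$ of
\begin{equation}\label{eq:beta}
\frac{\Gamma(J+1-N/2)}{k_N\,J!}\,\Str\big(1-\bF^2-[\nabla,\bF]-\nabla^2\big)^J.
\end{equation}
Here $[\nabla,T_b^{-1}]$ means $-T_b^{-1}[\nabla,T_b]T_b^{-1}$. This is defined in all directions tangent to $\mathcal Z$. By Lemma \ref{lem:green} and the resolvent identity, it is the actual derivative along $Z_t$. We define $\beta(\sigma)$ by the same formula with $\sigma_b$ in place of $P_b$.

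\begin{lemma}\label{lem:beta}
If $J$ is large in terms of $k,r,N$, then $\beta(P)$ is a continuous function of $b\in\bB$ and $\nu$, supported in $|\nu|\le\varepsilon/2$. For small $t$ the form $\beta(\sigma)$ is defined, and $\beta(\sigma)-\beta(P)=O(t)$ uniformly.
\end{lemma}
\begin{proof}
Measure orders in the scale $\|\cdot\|_{s,s}$, uniformly in $b$. If $\varphi$ is smooth on $\overline\Omega_b$, then $[T_b,\varphi]$ has order $k-1$, so $[T_b^{-1},\varphi]$ has order $-k-1$. The diagonal entries of $T_b^{-1}T_b=T_bT_b^{-1}=1$ show that $\psi(\mathsf G^2-1)\psi$ has order $-k$. Shift the scale on $E$ by $k$. Then $\bF$ has order $0$, and
\[ \bF^2-1=\psi[c(\phi),\mathsf G]\psi+\psi[\mathsf G,\psi^2]\mathsf G\psi+\psi^3(\mathsf G^2-1)\psi \]
has order $-1$. The orders of $[\nabla,\bF]$ and $\nabla^2$ are bounded in terms of $k$ and $r$.

Each term $A$ of degree $N$ in \eqref{eq:beta} contains at least $J-N$ factors $1-\bF^2$. So its kernel is supported in $\supp\psi\times\supp\psi$, and its order is at most $C-J$. For a fixed $s_0$ and large $J$, it maps the ordinary Sobolev space of order $s_0$ boundedly to that of order $s_0+n+1$. Let $e_p$, $p\in\mathbb Z^n$, be the Fourier basis of a torus containing the ball. The trace of $A$ is $\sum\langle Ae_p,e_p\rangle$. The terms are $O(|p|^{-n-1})$, and they are continuous by Lemma \ref{lem:green}. This proves the first claim.

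Only finitely many norms $\|\cdot\|_{s,s}$ were used. Between the corresponding completions, freezing the coefficients changes $T_b$, $[T_b,\varphi]$ and $[\nabla,T_b]$ by $O(t)$. The second claim follows from the Neumann series.
\end{proof}

\begin{proposition}\label{prop:exact}
For $0<t\le1$ we have $\ind P=\int_{Z_t}\beta(P)$.
\end{proposition}
\begin{proof}
Fix $t$ and transfer all operators to $M$. Formulas \eqref{eq:bott} and \eqref{eq:beta} make sense more generally. We allow any base $B$, any open set $\cX\subset B\times M$ with a connection as in section \ref{sec:conn}, and any $w\colon\cX\to\fg$ with $\{|w|\le\varepsilon/2\}$ compact. As parametrix we allow the generalized inverse $Q$ of $P$, or a convex combination of $Q$ and $Q_b$ where $Q_b$ is defined.

In each case $1-\bF^2$ has order $-1$ in the shifted scale $\cH^s$, by the calculation above. The first two derivatives of $\bF$ along $B$ have orders bounded in terms of $k,r$. So for large $J$ we may differentiate under the trace and use the trace property. With $\bA=\nabla+\bF$ we get
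\[ d\Str(1-\bA^2)^J=\Str[\bA,(1-\bA^2)^J]=0 \]
when $\dim B\le N+1$. The form depends only on the data near $\supp\psi$. As in Corollary \ref{cor:inv}, its integral is invariant under deformations, and is localized at $\{w=0\}$ on replacing $w$ by $Cw$.

Choose an embedding $\iota\colon M\to\fg$. Take $B=\fg$, $\nabla=d$, the parametrix $Q$, and $w=u\,\iota(y)-b$. At $u=0$ the operator $\bF$ commutes with the projection to $\ker D$. On the complement $\bF^2=1$, so the contribution is zero. On $\ker D$ we have $\bF=c(\phi)$. As a map to the unit ball, $b\mapsto\phi$ has degree $(-1)^N$. Hence
\begin{align*}
\int_\fg\Str(1-\bA^2)^J&=\ind P\cdot(-1)^{N(N-1)/2}\frac{J!}{(J-N)!}\int_{|y|<1}(1-|y|^2)^{J-N}dy\\
&=\ind P\cdot\frac{k_N\,J!}{\Gamma(J+1-N/2)}.
\end{align*}

At $u=1$ we linearize $w$ as in Step 2 of section \ref{sec:proof}, using the charts of Lemma \ref{lem:chart}. We arrive at $w=j_0(x)-\nu$. Here $j_0\colon\fh_{m,t}^\perp\to\fg$ is the differential of $\iota$ in the chart, and the base is the bundle $(\operatorname{im}j_0)^\perp$ over $M$. Since $N>2n$, the space of injective linear maps $\RR^n\to\fg$ is $n$-connected. So $j_0$ is homotopic to the inclusion through bundle monomorphisms $j_u$. The total spaces of $(\operatorname{im}j_u)^\perp$ form an oriented cobordism, over which we take $w=j_u(x)-\nu$. It ends at $Z_t$, with $w=x-\nu$. Finally let $C$ decrease to $1$, and deform the connection and the parametrix linearly to those that define $\beta(P)$.
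\end{proof}

\subsection{The limit cycle}
It remains to control the size of $M_t$. We use polynomial approximation, as in Yomdin's work on volume growth \cite{Yo87}.

\begin{lemma}\label{lem:vol}
For every $\delta>0$ we have $\vol(M_t)=O(t^{-\delta})$. In the real analytic case $\vol(M_t)$ is bounded.
\end{lemma}
\begin{proof}
In a coordinate cube, $\fh_{m,t}=\ker(A(m)\delta_t)$ for a smooth matrix $A$ of rank $n$. The projection to $\fh_{m,t}^\perp$ is $\delta_tA^T(A\delta_t^2A^T)^{-1}A\delta_t$. It is rational in $(A,t)$, and its first and second derivatives in $A$ are $O(t^{-K})$ for some $K$.

Divide the cube into $O(t^{-\delta})$ cubes of side about $t^{\delta/n}$. On each of them replace $A$ by its Taylor polynomial of a fixed degree $p$, with $p\delta/n>(n+1)K$. This changes the volume density of the graph by $O(1)$. Each new graph is a bounded semialgebraic set of bounded complexity, so its volume is bounded by Crofton's formula. Adding up gives the first claim.

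In the analytic case the $M_t$ form a bounded subanalytic family. The number of components of their intersections with affine planes is then uniformly bounded \cite{BM88}, and Crofton's formula applies directly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:singular}]
The volume of $Z_t\cap\{|\nu|\le\varepsilon\}$ is at most a constant times $\vol(M_t)$. By Lemmas \ref{lem:beta} and \ref{lem:vol},
\[ \int_{Z_t}\big(\beta(\sigma)-\beta(P)\big)=O(t^{1/2}). \]
The first formula now follows from Proposition \ref{prop:exact}.

In the analytic case the closed currents $Z_t$ have locally bounded mass. Along some sequence $t\to0$, chosen independently of $P$, they converge as measures to a closed current $Z$. It is supported over $\bB\cap\{t=0\}$. Extend $\beta(P)$ continuously, with compact support, to $\mathcal Z\times[0,1]$. We may then pass to the limit in Proposition \ref{prop:exact}. At $t=0$ we have $\beta(P)=\beta(\sigma)$, which gives the second formula.
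\end{proof}

\end{document}
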